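\documentclass{amsart}
\usepackage{amsfonts, amsmath, amsthm, amssymb}
\usepackage{booktabs}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\tS}{\widetilde{S}}
\newcommand{\df}[1]{\langle #1\rangle}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\numberwithin{equation}{section}

\begin{document}

\title[All Zeta-like Multizeta Values]{All Zeta-like Multizeta Values for $\F_q[t]$}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
For every $q$, and in every depth and weight, we determine the multizeta
values for $\F_q[t]$ that are rational multiples of the zeta value of the same
weight. The answer is a condition on digit sums, and the ratio is given by a
single formula. Beyond depth two, the known families turn out to be
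exhaustive. In depth two, further values occur when $q$ is not prime.
\end{abstract}

\maketitle

\section{Introduction}

The span of Thakur's multizeta values for $\F_q[t]$ now has a known basis
\cite{ND, CCM, IKLNP}. This does not, however, tell us which individual values
are proportional. The first question of that kind, taken up by Lara Rodr\'iguez
and Thakur \cite{LRT}, asks for the \emph{zeta-like} values, the rational
multiples of the Carlitz zeta value of the same weight. They proved that several
families are zeta-like and conjectured the full list in `even' weight. For the
other weights, a complete description does not seem to have been available even
as a conjecture (see \cite[\S 2]{LR}).

Here we answer the question for all $q$, all depths and all weights. The method
is to deform each power sum into a power series in a new variable. Being
zeta-like then amounts to the vanishing of a certain series up to the order given
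by the weight, and the orders of vanishing involved can be read off from digit
sums.

Section 2 sets up the notation. In Section 3 we review earlier work and state the
two theorems, and in Section 4 we turn them into explicit lists and compare these
with the conjectures of \cite{LRT}. The proofs occupy Section 5, and Section 6
has examples.

\section{Notation and definitions}

\begin{tabular}{l l}
$q$ & a power of the prime $p$,\\
$A,\ K,\ K_\infty$ & $\F_q[t]$, $\F_q(t)$, $\F_q((1/t))$,\\
$A_{d+}$ & the set of monic elements of $A$ of degree $d$,\\
$t_n,\ [n]$ & $t^{q^n}$, $t_n-t$,\\
$\ell_n,\ D_n$ & $\prod_{i=1}^n(t-t_i)$, $\prod_{i=0}^{n-1}(t_n-t_i)$,\\
$\sigma(n)$ & the sum of the base $q$ digits of $n$,\\
$[x^n]F$ & the coefficient of $x^n$ in $F$,\\
`even' & divisible by $q-1$.
\end{tabular}

\medskip

For $s\in\Z$, let $S_d(s)=\sum_{a\in A_{d+}}a^{-s}$, which is $0$ for $d<0$. For
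positive integers $s_1,\dotsc,s_r$, put
\[
S_d(s_1,\dotsc,s_r)=S_d(s_1)\,S_{<d}(s_2,\dotsc,s_r),\qquad
\zeta(s_1,\dotsc,s_r)=\sum_{d\ge0}S_d(s_1,\dotsc,s_r),
\]
where $S_{<d}=\sum_{j<d}S_j$, and $S_{<d}$ of the empty tuple is $1$. These
elements of $K_\infty$ are the multizeta values of \cite{T}, of depth $r$ and
weight $w=\sum s_i$. The value, or the tuple, is \emph{zeta-like} if
$\zeta(s_1,\dotsc,s_r)\in K\zeta(w)$, and \emph{eulerian} if it lies in
$K\tilde\pi^w$, where $\tilde\pi$ is the Carlitz period. By Carlitz's evaluation
of $\zeta(w)$ \cite{C}, eulerian means the same as zeta-like of `even' weight.
Two tuples are \emph{equivalent} if one is a power of $p$ times the other. Since
$\zeta(ps_1,\dotsc,ps_r)=\zeta(s_1,\dotsc,s_r)^p$, it is natural to list tuples
up to equivalence.

Our results are phrased in terms of one function of a positive integer $s$:
\begin{equation}\label{defQ}
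Q(s)=\max_{1\le p^e<q}\ \frac{q^{\,m(p^es)+1}}{p^e},\qquad\text{where}\quad
m(s)=\Big\lfloor\frac{\sigma(s-1)}{q-1}\Big\rfloor .
\end{equation}
Thus $Q(s)$ is a power of $p$, at least $q$, and for prime $q$ it is simply
$q^{m(s)+1}$. From $m(qs)=m(s)+1$ and $s\ge q^{m(s)}$ we get
\begin{equation}\label{propQ}
Q(ps)=p\,Q(s),\qquad Q(s)\le qs,\qquad Q(s)\nmid s.
\end{equation}
(The third property follows from the first and $Q\geq q$.) Call $s$
\emph{normalized} if $Q(s)$ is a power of $q$. Any $s$ becomes normalized on
multiplication by a power of $p$. For normalized $s$, the maximum in \eqref{defQ}
is attained at $e=0$, so $Q(s)=q^{m(s)+1}$ and $m(p^es)\le m(s)$ for
$1\le p^e<q$. As $\sigma(p^es-1)=\sigma(p^e(s-1))+p^e-1$, this says
\begin{equation}\label{norm}
\sigma(p^e(s-1))+p^e\le (m(s)+1)(q-1)\qquad(1\le p^e<q).
\end{equation}

\section{Known and new results on zeta-like values}

Extending examples of Thakur \cite{Tm}, Lara Rodr\'iguez and Thakur gave six
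zeta-like families of depth two \cite[Thm.~3.1]{LRT} and one of arbitrary depth
\cite[Thm.~3.2]{LRT}. Using the period interpretation of \cite{AT2}, Chang,
Papanikolas and Yu \cite{CPY} found a criterion for a tuple to be zeta-like, and
showed that removing the first entry of a zeta-like tuple leaves an eulerian one.
Kuan and Lin \cite{KL} made the criterion into an algorithm and conjectured more
families from its output. Chen \cite{Chen} proved that the families of arbitrary
depth conjectured in \cite{LRT, KL}, and a further one of depth three, are
zeta-like. In the converse direction, Le and Ngo Dac \cite{LN} determined the
zeta-like values of weight at most $q^2$.

Our first theorem finds all of them.

\begin{theorem}\label{main}
Let $q$ be any prime power and $r\ge2$. The value $\zeta(s_1,\dotsc,s_r)$, of
weight $w$, is zeta-like if and only if
\begin{enumerate}
\item[(i)] $s_2,\dotsc,s_r$ are `even',
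\item[(ii)] $w\le q^{r-i}\,Q(s_i)$ for $1\le i<r$, and
\item[(iii)] $w\le Q(s_r)\lceil s_r/Q(s_r)\rceil$.
\end{enumerate}
\end{theorem}

The second gives the ratio, and shows that every such relation already holds
degree by degree.

\begin{theorem}\label{ratio}
Let $(s_1,\dotsc,s_r)$ be zeta-like, of depth $r\ge 2$ and weight $w$. Put
\[
\lambda=S_{r-1}(s_1)S_{r-2}(s_2)\dotsm S_1(s_{r-1}),\qquad
\lambda'=S_r(s_1,\dotsc,s_r)-\lambda S_1(w).
\]
Then $S_d(s_1,\dotsc,s_r)=\lambda S_{d-r+1}(w)+\lambda'S_{d-r}(w)$ for all $d$,
so that
\[
\zeta(s_1,\dotsc,s_r)=(\lambda+\lambda')\,\zeta(w).
\]
Moreover $\lambda'=0$ unless $w=q^{r-1}Q(s_1)$. In particular, $\lambda'=0$ if
$w$ is not a power of $p$.
\end{theorem}

{\bf Remarks} (1) By Chang's theorem \cite{Ch}, for all other tuples
$\zeta(s_1,\dotsc,s_r)$ and $\zeta(w)$ are algebraically independent over $K$.

(2) When $q$ is not prime, the theorems give, for instance,
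\begin{equation}\label{new}
\zeta\big(pq^n,\ (q^2+\nu(q-1))q^n-1\big)=\ell_1^{-pq^n}\zeta(w)
\qquad(p\le\nu<q,\ n\ge1).
\end{equation}
For $q=4$ and $\nu=3$, these pairs, starting with $(8,99)$, are not equivalent to
any member of the families mentioned above. See Section 6.

\section{Explicit lists and the conjectures}

\begin{corollary}\label{two} {\bf Depth two.}
Let $P$ be a power of $p$, and let $a,b$ be integers of the form
\[
a=P\Big(1-\sum_{i=1}^{\mu}q^{-k_i}\Big),\qquad
b=P\sum_{i=1}^{\nu}(1-q^{-j_i}),
\]
where $1\le\mu<q$, $1\le\nu\le q$ and $k_i,j_i\ge1$. If $a+b\le\nu P$, then
$(a,b)$ is zeta-like. Conversely, every zeta-like pair with $Q(b)\ge Q(a)$ arises
in this way. The last inequality is automatic if $q$ is prime or if the weight is
`even'.
\end{corollary}

\begin{corollary}\label{three} {\bf Depth at least three.}
Up to equivalence, the zeta-like tuples of depth $r\ge3$ are exactly
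\begin{enumerate}
\item[(a)] $(q^n-k,\ (q-1)q^n,\dotsc,(q-1)q^{n+r-2})$, with $n\ge0$,
$0\le k<q^n$, $\sigma(k)<q$;
\item[(b)] $(1,\ q^2-1,\ (q-1)q^2,\dotsc,(q-1)q^{r-1})$;
\item[(c)] $(1,\ q^2-q,\ q^3-q^2+q-1)$, with $r=3$.
\end{enumerate}
\end{corollary}

These are the families of \cite{LRT, KL, Chen}. The point is that there are no
others. We also obtain Conjectures 4.1, 4.3(2) and 4.5 of \cite{LRT}, together
with the description of the eulerian tuples guessed there and in
\cite[\S6.2]{CPY}.

\begin{corollary}\label{conj} {\bf Tuple and weight restrictions.}
Let $r\ge2$.
\begin{enumerate}
\item If $(s_1,\dotsc,s_r)$ is zeta-like, then so is $(s_1,\dotsc,s_{r-1})$, and
$(q-1)s_i\le s_{i+1}\le(q^2-1)s_i$ for $1\le i<r$.
\item If $q$ is an odd prime, the weight of a zeta-like tuple of depth $r$ is a
power of $q$ times a number whose base $q$ digits are all nonzero, with at most
one of them equal to $1$.
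\item Up to equivalence, the eulerian pairs are $(q-1,(q-1)^2)$, the pairs
$(q^n-1,(q-1)q^n)$ and $((q-1)q^n,q^{n+2}-1-(q-1)q^n)$ for $n\ge1$, and, if
$q=2$, also $(1,3)$ and $(3,5)$. In depth at least three, the eulerian tuples are
those of type {\rm (a)} with $k=1$ if $q>2$, and all those of
Corollary~\ref{three} if $q=2$.
\end{enumerate}
\end{corollary}

\section{Proofs}

\subsection{Results that we use}
Let $Y$ be a new variable. For elements of $K[Y]$ we write $\deg_Y$, reserving
$\deg$ for the degree in $t$ on $K_\infty$.

\smallskip
{\bf (A)} (Carlitz, Anderson and Thakur \cite{C, AT1}; see also
\cite[3.2]{Tm}.) Put
\[
\Psi(x,Y)=\sum_{i\ge0}\psi_ix^{q^i},\qquad
\psi_i=\frac1{D_i}\prod_{k=1}^i(t_i-Y^{q^k}).
\]
Then $\Psi(x/\ell_d,t_d)$ is the Carlitz binomial
$\binom{x}{q^d}=D_d^{-1}\prod_{\deg a<d}(x-a)$, which equals $1$ on $A_{d+}$.
Define $h_s=[x^s]\,x/(1-\Psi)$ and, for `even' $s$, $g_s=[x^s]\,x/\Psi$.
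Logarithmic differentiation gives
\[
S_d(s)=h_s(t_d)/\ell_d^s,\qquad S_{<d}(s)=g_s(t_d)/\ell_d^s\qquad(d\ge0).
\]
Up to a factor in $K^\times$, the $h_s$ are the Anderson--Thakur polynomials.
Since $\deg_Y\psi_i=q(q^i-1)/(q-1)$, we have $\deg_Yh_s<qs/(q-1)$ and
$\deg_Yg_s\le qs/(q-1)$.

\smallskip
{\bf (B)} (Chang, Papanikolas and Yu \cite[Thm.~2.5.2, the remark after it, and
\S3.1]{CPY}.) Let $(s_1,\dotsc,s_r)$ be zeta-like, $r\ge2$, and put
$w_i=s_i+\dotsb+s_r$. Then $(s_i,\dotsc,s_r)$ is eulerian for $i\ge2$, so
$s_2,\dotsc,s_r$ are `even'. Further, there are $c\in K$ and
$\delta_1,\dotsc,\delta_r\in K[Y]$ such that, with $\delta_{r+1}=1$,
\begin{equation}\label{cpy}
\begin{aligned}
\delta_1(Y^q)&=(t-Y^q)^{w}\,(\delta_1+h_{s_1}\delta_2-c\,h_w),\\
\delta_i(Y^q)&=(t-Y^q)^{w_i}(\delta_i+h_{s_i}\delta_{i+1})\qquad(2\le i\le r).
\end{aligned}
\end{equation}
To pass from their equations to these, write $Y$ for their $\theta$ and apply one
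Frobenius twist. Their $\delta_i$ are polynomials in $t$ over
$\overline{\F_q(Y)}$. Comparing coefficients of powers of $t$ from the top down
shows, for $i=r,\dotsc,1$ in turn, that they lie in $\F_q[Y][t]$, where the twist
is $Y\mapsto Y^q$. It remains to rescale them by elements of $K^\times$.

\smallskip
{\bf (C)} (Sheats \cite[Lemma~1.3, Thm.~1.4]{Sh}.) A \emph{$d$-splitting} of
$k>0$ is a sum $k=k_0+\dotsb+k_d$ of nonnegative integers, without carries in
base $p$, in which $k_0,\dotsc,k_{d-1}$ are positive and `even'. We have
$S_d(-k)\ne0$ if and only if $k$ has a $d$-splitting, and then $\deg S_d(-k)$ is
the largest value of $\sum jk_j$ over all of them. By B\"ockle's form
\cite[Thm.~1.2]{B} of this result, this happens exactly when
$\sigma(p^ek)\ge d(q-1)$ for $1\le p^e<q$.

\smallskip
{\bf (D)} (The trace formula \cite{Dw, An}.) Let $k=\sum\kappa_iq^i$ in base $q$,
let $F=\prod(t_i-Y)^{\kappa_i}=\sum_{n\in\Z}F_nY^n$, and let
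$d=\lfloor\sigma(k)/(q-1)\rfloor$. Then
\[
\sum_{n\ge0}S_n(-k)T^n=\det\big(1-T(F_{qi-j})_{1\le i,j\le d}\big).
\]
In particular, $S_d(-k)=\pm\det(F_{qi-j})_{1\le i,j\le d}$. We recall the reason.
The left side is $\prod_v(1-v^kT^{\deg v})^{-1}$, over the monic primes $v$, and
$v^k=\prod_{v(\xi)=0}F(\xi)$. Lift $F$ to characteristic zero, keeping its
degree, and let $N=(F_{qi-j})_{0\le i,j\le d}$. The sum of
$F(\xi)F(\xi^q)\dotsm F(\xi^{q^{n-1}})$ over $\xi^{q^n-1}=1$ is
$(q^n-1)\operatorname{tr}N^n$. So the product over $v\ne t$ lifts to
$\det(1-TN)/\det(1-qTN)$. Reduce modulo $p$, and note that the row
$(F_0,0,\dotsc,0)$ of $N$ cancels the factor at $v=t$.

\subsection{Deforming the power sums}
Put $z=Y-t$, so that $Y^{q^k}=t_k+z^{q^k}$, and
\[
W_d=\prod_{k>d}\frac{t-Y^{q^k}}{t-t_k}
=\prod_{k>d}\Big(1+\frac{z^{q^k}}{[k]}\Big)\in K[[z^{q^{d+1}}]]^\times .
\]
We say that $f\in K[Y]$ \emph{represents} the sequence
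$(f(t_d)/\ell_d^s)_{d\ge0}$ \emph{in weight $s$}. The sequence determines $f$.
With the weight understood, we set
\[
\df f_d=f(Y^{q^d})\,(W_d/\ell_d)^s\in K[[z^{q^d}]],\qquad
\gamma(f)=\frac{qs}{q-1}-\deg_Yf .
\]
The constant term of $\df f_d$ is the $d$-th term of the sequence. Weights add
under products, and $\df{ff'}_d=\df f_d\df{f'}_d$. If $f$ represents $(u_d)$,
then $f'$ represents $(u_{d+1})$ in the same weight if and only if
$f(Y^q)=(t-Y^q)^sf'$. In that case
\begin{equation}\label{shift}
\df{f'}_d=\df f_{d+1},\qquad \gamma(f')=q\,\gamma(f).
\end{equation}
Let $\tS_d(s)=\df{h_s}_d$, taken in weight $s$. Since $S_d(ps)=S_d(s)^p$, we have
$h_{ps}=h_s^p$ and $\tS_d(ps)=\tS_d(s)^p$. For $X\in K[[z]]$, let $X^+$ denote
$X$ minus its constant term.

These series are normalized expansions along the diagonal of the terms of the
Anderson--Thakur series \cite{AT2}. Taylor coefficients of the latter were
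related to logarithms of $t$-modules in \cite{CGM}.

We shall also need $\infty$-adic estimates. Put $u=z/t$ and
$R=\F_q[[1/t]][[u]]$.

\begin{lemma}\label{basic}
Let $s\ge1$ and $d\ge0$.
\begin{enumerate}
\item $\tS_d(s)^+\equiv0\pmod{z^s}$.
\item $\tS_d(s)\in t^{-ds}R$.
\item Modulo $t^{-1}R$, the series $(1+u)^{qs/(q-1)}\,\tS_0(s)$ is a polynomial
in $u$ of degree less than $s$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $E(x)=\Psi(xW_d/\ell_d,Y^{q^d})=\sum e_ix^{q^i}$. Then
\begin{equation}\label{gen}
\sum_{s\ge1}\tS_d(s)x^s=\frac{e_0x}{1-E(x)}=-x\frac{\partial}{\partial x}\log(1-E(x)).
\end{equation}
From the definitions, for $N>\max(i,d)$,
\begin{equation}\label{ei}
e_i\equiv\frac{\prod_{d<k<N}(t_i-Y^{q^k})}{\prod_{0\le k<N,\ k\ne i}(t_i-t_k)}
\pmod{z^{q^N}}.
\end{equation}
In particular $z^{q^i}$ divides $e_i$ for $i>d$. For $a\in A_{d+}$, apply
Lagrange interpolation at $t_0,\dotsc,t_{N-1}$ to the polynomial
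$a(X)\prod_{d<k<N}(X-Y^{q^k})$, which is monic of degree $N-1$ in $X$. Comparing
leading coefficients gives $E(a)\equiv1\pmod{z^{q^N}}$. Hence $E(a)=1$.

So for $n\ge1$ the coefficient $[z^n]E$ is a polynomial in $x$, of degree at most
$\max(n,q^d)$, which vanishes on $A_{d+}$. It follows that
$1-E=\big(1-\binom{x}{q^d}\big)U$ for a unit $U$ of $K[[z,zx]]$. By \eqref{gen},
$\sum_s\tS_d(s)^+x^s=-xU^{-1}\partial U/\partial x$ lies in $K[[z,zx]]$. This
proves (1).

We have $t_i-Y^{q^k}\in t_{\max(i,k)}R$, and $t_i-t_k\in t_{\max(i,k)}R^\times$
for $k\ne i$. So \eqref{ei} gives $e_i\in t_i^{-d}R$, that is,
$E(t^dx)\in R[[x]]$. This proves (2).

Modulo $t^{-1}R$, we have $\psi_i\equiv-u^{q^i}$ for $i\ge1$, so $h_s$ reduces to
a polynomial of degree less than $s$ in $u$. Also
$W_0\equiv\prod_{k\ge1}(1+u)^{q^k}=(1+u)^{-q/(q-1)}$. This proves (3).
\end{proof}

\subsection{A characterization of the power sums}
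Property (1) of the lemma determines the power sums up to shifts. Working in
weight $s$, consider the $K$-vector space
\[
V_s=\{f\in K[Y]:\ \deg_Yf<qs/(q-1),\ \ \df f_d^+\equiv0\ (\mathrm{mod}\ z^s)
\text{ for all }d\ge0\}.
\]
It contains $h_s$. For polynomial interpolation of twisted power sums in several
variables, which is related to the next statement, see \cite{De, PP}.

\begin{proposition}\label{basis}
Let $\dim V_s=n+1$. Then $n\ge m(s)+1$, and $V_s$ has a basis $H_0,\dotsc,H_n$ in
which $H_e$ represents $(S_{d-e}(s))_{d\ge0}$. Moreover $H_n\notin K[Y^q]$.
\end{proposition}

\begin{proof}
The congruences impose
$\sum_{d\ge0}\lfloor(s-1)/q^d\rfloor=(q(s-1)-\sigma(s-1))/(q-1)$ linear
conditions on a space of dimension at least $qs/(q-1)$. So
$n+1\ge(q+\sigma(s-1))/(q-1)>m(s)+1$.

For nonzero $f\in V_s$, let $o(f)$ be the least $d$ with $f(t_d)\ne0$. The
function $o$ takes exactly $n+1$ values. If $o(f)>0$, the congruence for $d=0$
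gives $f=(t-Y)^s\epsilon(Y)$ with $\epsilon\in K[Y]$. By \eqref{shift},
$f'=\epsilon(Y^q)$ then lies in $V_s$, and $o(f')=o(f)-1$. So the values of $o$
are $0,\dotsc,n$. Choose $H_n$ with $o(H_n)=n$, scaled so that the first nonzero
term of its sequence is $1$, and put $H_{e-1}=H_e'$. These form a basis. If
$H_n$ were of the form $\epsilon(Y^q)$, then $(t-Y)^s\epsilon(Y)$ would be an
element of $V_s$ with $o=n+1$, which is impossible.

It remains to show that $H_0=h_s$. Let $H_0$ represent $(u_d)$, and write
$h_s=\sum c_eH_e$. Then $c_0=1$ and
\[
L(T):=\sum_dS_d(s)T^d=c(T)L_0(T),\quad\text{where}\quad
c(T)=\sum_ec_eT^e,\ \ L_0(T)=\sum_du_dT^d.
\]
We locate the zeros of $c(T)$ at every place of $K$.

Since $\gamma(H_0)>0$, we have $\deg u_d\to-\infty$. So $L_0$ converges on the
closed unit disc at $\infty$. On that disc $|L(T)-1|<1$, so $c(T)$ has no zero
there. Hence $\deg c_e<0$ for $e\ge1$.

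Let $v$ be a monic prime of degree $k$. Then $t_{d+k}\equiv t_d\pmod{v^{q^d}}$.
Raising the coefficients in $\prod_{i=1}^k(X-t_i)\equiv v(X)\pmod v$ to the power
$q^d$ and putting $X=t$, we also get $\ell_{d+k}/\ell_d\equiv v\pmod{v^{q^d}}$.
Therefore
\[
v^su_{d+k}-u_d=\ell_{d+k}^{-s}\big(v^sH_0(t_{d+k})-(\ell_{d+k}/\ell_d)^sH_0(t_d)\big)
\]
has order at least $q^d-O(d)$ at $v$, and $(1-T^k/v^s)L_0(T)$ converges on the
$v$-adic unit disc. On the other hand,
$(1-T^k/v^s)L(T)=\sum a^{-s}T^{\deg a}$, summed over the monic $a$ prime to $v$.
This series has $v$-integral coefficients and constant term $1$, so it has no
zero in the open unit disc. Neither then has $c(T)$, so the $c_e$ are
$v$-integral.

Thus for $e\ge1$, $c_e$ is an element of $A$ of negative degree, and is $0$.
\end{proof}

\begin{lemma}\label{decay}
For $s\ge1$ and $d\ge0$, we have $S_d(s)\ne0$ and
\[
Q(s)/(q-1)\le\gamma(h_s)\le Q(s).
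\]
If $s$ is normalized, then $n=m(s)+1$ in Proposition~\ref{basis}.
\end{lemma}

The non-vanishing, and the passage to positive $s$ in Sheats' theorem, are due to
Thakur \cite{Tp}.

\begin{proof}
We may assume that $s$ is normalized. Write $m=m(s)$. Choose $N>m$ with $q^N>s$,
and put $k=(q-1)q^N-s=(q^{N+1}-1)-(s-1+q^N)$. By \eqref{norm},
\[
\sigma(p^ek)=(N+1)(q-1)-\sigma(p^e(s-1))-p^e\ge(N-m)(q-1)\qquad(1\le p^e<q).
\]
By (C), $k$ has an $(N-m)$-splitting. Keep its parts $k_0,\dotsc,k_{N-m-1}$,
discard the last one, and continue with
\[
k_j=q^{j+m}+(q-2)q^{j+m+1}=(q-1)^2q^{j+m}\qquad(j\ge N-m).
\]
The digit of $k$ at $q^N$ is $q-2$, so no carries appear. Thus for any $d$ and
all large $L$, the parts $k_0,\dotsc,k_{d-1}$ begin a $d$-splitting of $q^L-s$.
By (C), $\deg S_d(s-q^L)\ge d(q^L-s)-\sum_{j<d}(d-j)k_j$. As $L\to\infty$,
$t^{-dq^L}S_d(s-q^L)$ tends to $S_d(s)$. Hence $S_d(s)\ne0$, and
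\[
\deg S_d(s)\ge-ds-\sum_{j<d}(d-j)k_j\ge-q^{m+1}q^d-O(d).
\]
By (A), $\deg S_d(s)=-\gamma(h_s)q^d+O(1)$. So $\gamma(h_s)\le q^{m+1}$.

Now $\gamma(H_n)$ is a positive integer multiple of $1/(q-1)$, so
$\gamma(h_s)=q^n\gamma(H_n)\ge q^n/(q-1)$. This forces $n\le m+1$. Hence $n=m+1$,
and the lower bound follows.
\end{proof}

\subsection{Orders of vanishing}

\begin{lemma}\label{interp}
Let $\nu=\sum\nu_iq^i$ in base $q$, and let $l\ge1$ satisfy
\[
\sigma(\nu)>(l-1)(q-1),\qquad\sigma(p^e\nu)\le l(q-1)\quad(1\le p^e<q).
\]
Let $G\in K[Y]$ have $\deg_YG<\sigma(\nu)+l$, and suppose that
$G\equiv G(t_i)\pmod{(Y-t_i)^{\nu_i+1}}$ for all $i$. Then $G\in K[Y^q]$.
\end{lemma}

\begin{proof}
Choose $N>l$ with $q^N>\nu+1$. Put $k=q^N-1-\nu$ and $d=N-l$. Then
$\sigma(p^ek)=N(q-1)-\sigma(p^e\nu)\ge d(q-1)$, and $\sigma(k)<(d+1)(q-1)$. Let
$F=\prod_{i<N}(t_i-Y)^{q-1-\nu_i}$, which has degree $\sigma(k)$. By (C) and (D),
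the matrix $(F_{qi-j})_{1\le i,j\le d}$ is invertible.

Let $\Delta(X)=\prod_{i<N}(t_i^q-X)$, and let $B(X)$ be the polynomial of degree
less than $N$ with $B(t_i^q)=G(t_i)$ for $i<N$. Then $G-B(Y^q)$ is divisible by
\[
\prod_{i<N}(t_i-Y)^{\nu_i+1}=\Delta(Y^q)/F.
\]
So $F\,B(Y^q)/\Delta(Y^q)$ differs by a polynomial from $FG/\Delta(Y^q)$, whose
degree in $Y$ is less than $N(q-1)+l-qN=-d$. Expand
$B/\Delta=\sum_{i\ge1}\beta_iX^{-i}$. The coefficients of $Y^{-1},\dotsc,Y^{-d}$
give
\[
\sum_{i\ge1}F_{qi-j}\,\beta_i=0\qquad(1\le j\le d).
\]
For $i>d$ we have $qi-j>\sigma(k)$, so only $i\le d$ occur. Hence
$\beta_1=\dotsb=\beta_d=0$, and $B$ has degree at most $l-1$. Since
$q(l-1)<\sigma(\nu)+l$, the polynomial $G-B(Y^q)$ has degree less than
$\sigma(\nu)+l$. It has a divisor of degree $\sigma(\nu)+N$, so it is zero.
\end{proof}

\begin{proposition}\label{order}
Let $s\ge1$ and $d\ge0$. Every exponent of $z$ occurring in $\tS_d(s)^+$ is at
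least $s$ and is divisible by $q^dQ(s)$. Among the integers with these two
properties, the least one not divisible by $q^{d+1}Q(s)$ does occur.
\end{proposition}

\begin{proof}
The statements for $s$ and $ps$ are equivalent, so let $s$ be normalized. Write
$m=m(s)$, $H=H_{m+1}$ and $j=d+m+1$. Then $q^j=q^dQ(s)$, and
$\tS_d(s)=\df H_j\in K[[z^{q^j}]]$ by \eqref{shift}. With Lemma~\ref{basic}(1),
this proves the first assertion.

Let $\alpha$ be the integer in the second assertion, and suppose that it does not
occur. Put $\rho_j=\alpha/q^j$, and $\rho_i=\lfloor(s-1)/q^i\rfloor$ for
$i\ne j$. With $\xi=z^{q^i}$, the series $\df H_i$ has no term $\xi^k$ with
$k\le\rho_i$ and $q\nmid k$. As it is $H(t_i+\xi)$ times a unit of $K[[\xi^q]]$,
the same is true of $H(t_i+\xi)$.

Write $\rho_i=q\rho_i'+\nu_i$, with $0\le\nu_i<q$. The $K[Y^q]$-module
$K[Y]/K[Y^q]$ is free on the $(Y-t_i)^k$, $0<k<q$. So the class of $H$ in it is
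divisible by $(Y-t_i)^{q\rho_i'}$, for each $i$. The module is also free on the
$Y^k$, $0<k<q$. Hence the sum of the terms of $H$ with exponent not divisible by
$q$ has the form
\[
G\cdot\prod_i(Y-t_i)^{q\rho_i'},\qquad\text{where}\quad
G\equiv G(t_i)\pmod{(Y-t_i)^{\nu_i+1}}\ \text{ for all }i.
\]
By Proposition~\ref{basis} and Lemma~\ref{decay}, $H\notin K[Y^q]$, and so
$G\notin K[Y^q]$.

Put $\nu=\sum\nu_iq^i$. There are two cases.
\begin{itemize}
\item If the digit of $s-1$ at $q^j$ is less than $q-1$, then
$\rho_j=\lfloor(s-1)/q^j\rfloor+1$ and $\nu=s-1+q^j$. Put $l=m+1$.
\item If that digit is $q-1$, then $\rho_j=\lfloor(s-1)/q^j\rfloor+2$ and
$\nu=s-1-(q-1)q^j+q^j$. Put $l=m$.
\end{itemize}
In both cases, $l\ge1$ and $\sigma(\nu)>(l-1)(q-1)$, while \eqref{norm} gives
$\sigma(p^e\nu)\le l(q-1)$. Also, from
$\sum_{i\ge1}\lfloor(s-1)/q^i\rfloor=(s-1-\sigma(s-1))/(q-1)$ we get
$\sum\rho_i'=(s-\sigma(\nu))/(q-1)$ in both cases. Therefore
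\[
\deg_YG<\frac{qs}{q-1}-q\sum_i\rho_i'=\frac{q\,\sigma(\nu)}{q-1}\le\sigma(\nu)+l.
\]
This contradicts Lemma~\ref{interp}.
\end{proof}

\subsection{Deforming the iterated sums}
Fix a tuple $(s_1,\dotsc,s_r)$, $r\ge2$, and put
\[
w_i=s_i+\dotsb+s_r,\qquad Q_i=q^{r-i}Q(s_i),\qquad M_i=Q_i\lceil s_i/Q_i\rceil.
\]
Define series $C_d^i\in z^{q^d}K[[z^{q^d}]]$ by $C_d^{r+1}=0$ and
\begin{equation}\label{rec}
C_d^i=-\sum_{j\ge d}S_{<j}(s_{i+1},\dotsc,s_r)\,\tS_j(s_i)^+
-\sum_{j\ge d}\tS_j(s_i)\,C_j^{i+1}.
\end{equation}
The sums converge $z$-adically. Only the terms with $j\ge r-i$ contribute to the
first sum, so it is divisible by $z^{M_i}$, by Proposition~\ref{order}. Hence
\begin{equation}\label{lower}
C_d^i\equiv0\pmod{z^{\min(M_i,\dotsc,M_r)}}.
\end{equation}

Put $\delta_{r+1}=1$, in weight $0$. Suppose that for each $k$ with $i<k\le r$, a
polynomial $\delta_k$ represents $(S_{<d}(s_k,\dotsc,s_r))_d$ in weight $w_k$.
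We claim that
\begin{equation}\label{match}
\df{\delta_{i+1}}_d^+=C_d^{i+1},\qquad
\df{h_{s_i}\delta_{i+1}}_d^+=C_{d+1}^i-C_d^i.
\end{equation}
The second equality follows from the first and \eqref{rec}. The first is trivial
for $i=r$. For $i<r$, the polynomial
$\delta_{i+1}+h_{s_{i+1}}\delta_{i+2}$ represents the shifted sequence, so
\[
\df{\delta_{i+1}}_{d+1}-\df{\delta_{i+1}}_d=\df{h_{s_{i+1}}\delta_{i+2}}_d
\]
by \eqref{shift}. By descending induction on $i$, the two sides of the first
equality therefore have the same differences in $d$. Both tend to $0$ as
$d\to\infty$, which proves the claim.

\begin{proof}[Proof of sufficiency in Theorem~\ref{main}]
Assume (i)--(iii), so that $M_i\ge w$ for all $i$. We construct
$\delta_r,\dotsc,\delta_2$ as above, with $\gamma(\delta_k)\ge0$, starting from
$\delta_r=g_{s_r}$.

Given $\delta_{i+1},\dotsc,\delta_r$, the polynomial $f=h_{s_i}\delta_{i+1}$
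represents $(S_d(s_i,\dotsc,s_r))_d$ in weight $w_i$, and
$\gamma(f)\ge\gamma(h_{s_i})>0$. By \eqref{lower} and \eqref{match}, it lies in
$V_{w_i}$. Write $f=\sum\lambda_eH_e$ in the basis of Proposition~\ref{basis}.
Then
\begin{equation}\label{shifts}
S_d(s_i,\dotsc,s_r)=\sum_e\lambda_eS_{d-e}(w_i)\qquad(d\ge0).
\end{equation}
If $i\ge2$, then $w_i$ is `even', and we can continue with
\[
\delta_i=\sum_e\lambda_e(g_{w_i}-H_1-\dotsb-H_e).
\]
For $i=1$, summing \eqref{shifts} over $d$ shows that the tuple is zeta-like.
\end{proof}

\begin{proof}[Proof of necessity in Theorem~\ref{main}]
Let the tuple be zeta-like, and write $a=s_1$, $b=s_r$. Condition (i) is part of
(B). By induction on the depth, we may assume that $(s_2,\dotsc,s_r)$ satisfies
(ii) and (iii) if $r\ge3$.

Take $\delta_i$ as in \eqref{cpy}. Each $\delta_i$ is divisible by
$(t-Y)^{w_i}$. So $\delta_i(t)=0$, and putting $Y=t_d$ in \eqref{cpy} shows that
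$\delta_i$ represents $(S_{<d}(s_i,\dotsc,s_r))_d$ for $i\ge2$. By \eqref{shift}
and \eqref{match}, the first equation of \eqref{cpy} gives
\[
\df{\delta_1}_{d+1}^+-\df{\delta_1}_d^+=C_{d+1}^1-C_d^1-c\,\tS_d(w)^+.
\]
Sum over $d$. Since $z^w$ divides $\df{\delta_1}_0$ and every $\tS_d(w)^+$, we
get
\begin{equation}\label{key}
C_0^1\equiv0\pmod{z^w}.
\end{equation}

\smallskip
\emph{Step 1: reduction at infinity.}
By Lemma~\ref{basic}(2), all $C_d^i$ lie in $R$, and
\begin{equation}\label{red}
C_0^i\equiv-\tS_0(s_i)C_0^{i+1}\ \ (\mathrm{mod}\ t^{-s_i}R)\quad(i<r),\qquad
C_0^r\equiv1-\tS_0(b)\ \ (\mathrm{mod}\ t^{-1}R).
\end{equation}
Each $\tS_0(s_i)$ has constant term $1$, so it is a unit of $R$. Thus \eqref{key}
gives $\tS_0(b)\equiv1$ modulo $(t^{-1},u^w)$. Put $b^*=qb/(q-1)$, an integer. By
Lemma~\ref{basic}(3), $\binom{b^*}{k}\equiv0\pmod p$ for $b\le k<w$. Hence
$w\le b^*$, which implies
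\begin{equation}\label{size}
(q-1)a\le b.
\end{equation}
Moreover,
\begin{equation}\label{gap}
\text{if $P$ is a power of $p$, $1\le\nu<q$ and $\nu P>b$, then $\nu P\ge w$.}
\end{equation}
Indeed, otherwise $\nu P<b^*<\nu Pq/(q-1)\le(\nu+1)P$, and Lucas' theorem gives
$\binom{b^*}{\nu P}\equiv1$.

For $1<i<r$, the induction hypothesis gives $Q_i\ge w_2>b$. So $Q_i\ge w$, by
\eqref{gap}. It remains to prove that $Q_1\ge w$ and $M_r\ge w$.

\smallskip
\emph{Step 2: two series.}
Let $\alpha$ be the least multiple of $Q_1$ that is at least $a$ and is not
divisible by $qQ_1$. Define $\beta$ in the same way from $Q_r$ and $b$, so that
$\beta<b+2Q_r$. Put
\[
\mathcal A=\sum_{j\ge r-1}S_{<j}(s_2,\dotsc,s_r)\,\tS_j(a)^+\in K[[z^{Q_1}]].
\]
The terms with $j\ge r$ lie in $K[[z^{qQ_1}]]$, and
$S_{<r-1}(s_2,\dotsc,s_r)=\prod_{i\ge2}S_{r-i}(s_i)\ne0$. So
$[z^\alpha]\mathcal A\ne0$, by Proposition~\ref{order}. We have $M_r>b$ by
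\eqref{propQ}, so all $C_j^2$ are divisible by $z^{b+1}$, by \eqref{lower}. Then
so is $\mathcal A$, by \eqref{rec} and \eqref{key}. Thus
\begin{equation}\label{alpha}
\alpha>b.
\end{equation}

When $r=2$, we also put $\mathcal B=\sum_{j\ge0}S_j(a)C_j^2\in K[[z^{Q_2}]]$. It
is congruent to $-\tS_0(b)^+$ modulo $K[[z^{qQ_2}]]$. Further, $z^w$ divides each
$\tS_j(a)^+C_j^2$. So
\begin{equation}\label{AB}
[z^\beta]\mathcal B\ne0,\qquad\mathcal A+\mathcal B\equiv0\pmod{z^w}\qquad(r=2).
\end{equation}

\smallskip
\emph{Step 3: $Q_1\ge w$.}
Let $\mu=\lceil a/Q_1\rceil$. Then $\alpha=\mu Q_1$ if $q\nmid\mu$, and
$\alpha=(\mu+1)Q_1$ otherwise. If $\mu=1$, we are done by \eqref{alpha} and
\eqref{gap}. Suppose that $\mu\ge2$, so that $Q_1<a$. If $q>2$, then
$\alpha\le2(\mu-1)Q_1<2a\le b$ by \eqref{size}, contrary to \eqref{alpha}.

For the rest of this step, let $q=2$. Let $P$ be the power of $2$ with
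$P\le b<2P$. By \eqref{gap}, $w\le2P$. So $Q_1<a\le P$, and $\mu Q_1\le P$. Now
\eqref{alpha} forces
\[
\mu Q_1=P,\qquad\alpha=P+Q_1<w,\qquad a>P-Q_1\ge P/2.
\]
If $r\ge3$, then $Q_{r-1}\ge w>P$ gives $4s_{r-1}\ge Q_{r-1}\ge2P$. So
$w>P/2+P/2+P$, which is false. Hence $r=2$.

By \eqref{AB}, $z^\alpha$ occurs in $\mathcal B$. As $\alpha$ is an odd multiple
of $Q_1$, we get $Q_2\le Q_1$. If $Q_2<Q_1$, then $\beta<b+Q_1<w$ and
$Q_1\nmid\beta$, contrary to \eqref{AB}. So $Q_1=Q_2=:Q=2^n$, where
$n=\sigma(b-1)+1$, and $P<b<P+Q$. Put $k=P+Q-b$. From $b-1=P+(Q-1-k)$ we find
$\sigma(k)=2$. Write $k=2^i+2^j$, with $i<j<n$.

We now compute $[z^\alpha]C_0^2$ directly. By \eqref{match},
$C_0^2=W_0^b\,g_b$, and
\[
g_b=\sum_{\kappa\ge0}[x^{b+\kappa}](\Psi-x)^\kappa .
\]
For $l\ge1$, the lowest term of $\psi_l$ in $z$ is $z^{2^l}/[l]$. So the
$\kappa$-th summand is divisible by $z^{b+\kappa}$. It vanishes unless
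$\sigma(b+\kappa)\le\sigma(\kappa)$. For $\kappa<k$, put $\kappa'=k-1-\kappa$. In
the sum $\kappa+\kappa'=2^j+2^i-1$, carries can only come from the places
$i,\dotsc,j-1$. So $\sigma(\kappa)+\sigma(\kappa')\le(i+1)+(j-i)\le n$, and
\[
\sigma(b+\kappa)=\sigma(P+Q-1-\kappa')=n+1-\sigma(\kappa')>\sigma(\kappa).
\]
Thus the summands with $\kappa<k$ vanish, and
\[
[z^\alpha]C_0^2=[x^{P+Q}]\Big(\sum_{l\ge1}\frac{x^{2^l}}{[l]}\Big)^{2^i+2^j}
=\frac{(t^P+t^Q)(t_i+t_j)}{(t^P+t_i)(t^P+t_j)(t^Q+t_i)(t^Q+t_j)}.
\]
Hence $[u^\alpha]C_0^2$ has degree $2^j-Q>-a$. But by \eqref{key} and
\eqref{red}, $C_0^2\equiv0$ modulo $(t^{-a},u^w)$. This contradiction completes
the proof of (ii).

\smallskip
\emph{Step 4: $M_r\ge w$.}
Suppose that $M_r<w$, and now write $M_r=\mu Q_r$.

Assume first that $q\nmid\mu$, and work modulo $z^{M_r+1}$. By
Proposition~\ref{order}, $\tS_j(b)^+\equiv0$ for $j\ge1$, while
$\tS_0(b)^+\not\equiv0$. By (ii), the first sum in \eqref{rec} vanishes for
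$i<r$. So $C_d^i\equiv0$ for all $i$ and all $d\ge1$, and
\[
C_0^1\equiv\pm\tS_0(s_1)\dotsm\tS_0(s_{r-1})\,\tS_0(b)^+\not\equiv0,
\]
contrary to \eqref{key}.

So $q\mid\mu$. Applying \eqref{gap} to $M_r=(\mu/q)\cdot qQ_r$, we get
$\mu\ge q^2$. Then $q^2Q_r<w\le Q_{r-1}$. Both ends are powers of $p$, and
$Q_{r-1}\le q^2s_{r-1}$ by \eqref{propQ}, so $s_{r-1}\ge2Q_r$. If $r\ge3$, this
contradicts (iii) for $(s_2,\dotsc,s_r)$, which gives $s_{r-1}\le M_r-b<Q_r$. If
$r=2$, it gives $\beta<b+2Q_2\le w$. This contradicts \eqref{AB}, because
$\mathcal A\equiv0\pmod{z^w}$ by (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ratio}]
By Theorem~\ref{main}, the tuple satisfies (i)--(iii), so \eqref{shifts} holds
with $i=1$. Taking $d=0,\dotsc,r$ there gives $\lambda_e=0$ for $e<r-1$,
$\lambda_{r-1}=\lambda\ne0$ and $\lambda_r=\lambda'$. Let $e$ be the largest
index with $\lambda_e\ne0$. The degrees of $H_0,H_1,\dotsc$ increase strictly, by
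\eqref{shift}, so $f=h_{s_1}\delta_2$ has $\gamma(f)=q^{-e}\gamma(h_w)$. Since
$\gamma(f)\ge\gamma(h_{s_1})$, Lemma~\ref{decay} gives
\begin{equation}\label{last}
\frac{q^eQ(s_1)}{q-1}\le\gamma(h_w)\le\frac{qw}{q-1}.
\end{equation}
With (ii), this reads $q^{e-1}Q(s_1)\le w\le q^{r-1}Q(s_1)$. So $e\le r$, and
$e=r$ only if $w=q^{r-1}Q(s_1)$.
\end{proof}

\subsection{The lists}

\begin{lemma}\label{shape}
Below, $P$ is a power of $p$, and the $k_i$, $j_i$ are positive integers.
\begin{enumerate}
\item If $a\le Q(a)$, then $a=Q(a)(1-\sum_{i=1}^\mu q^{-k_i})$ with $1\le\mu<q$,
and with $\mu=1$ if $a$ is `even'. Conversely, if
$a=P(1-\sum_{i=1}^\mu q^{-k_i})$ with $0\le\mu<q$, then $Q(a)\ge P$.
\item If $b$ is `even' and $\nu=\lceil b/Q(b)\rceil\le q$, then
$b=Q(b)\sum_{i=1}^\nu(1-q^{-j_i})$. Conversely, if
$b=P\sum_{i=1}^\nu(1-q^{-j_i})$ with $1\le\nu\le q$, then $b$ is `even' and
$Q(b)\lceil b/Q(b)\rceil\ge\nu P$.
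\end{enumerate}
\end{lemma}

\begin{proof}
After multiplying by a power of $p$, we may assume that $Q(a)$, $Q(b)$ or $P$, as
the case may be, is $q^n$ with $n$ large. For $1\le\nu\le q$ and $0\le k<q^n$,
\[
\sigma(\nu q^n-k-1)=n(q-1)+\nu-1-\sigma(k).
\]
If $Q(s)=q^n$, then $(n-1)(q-1)\le\sigma(s-1)<n(q-1)$, and
$\sigma(s-1)=n(q-1)-1$ if $s$ is `even'. For $s=\nu q^n-k$, this says
$\nu\le\sigma(k)\le\nu+q-2$, with $\sigma(k)=\nu$ in the `even' case. This proves
the direct statements. Conversely, $\sigma(k)\le\nu+q-2$ gives
$Q(\nu q^n-k)\ge q^n$. This proves the converses, except when
$b=q\cdot q^n-q^n$. In that case $Q(b)=q^nQ(q-1)\ge q^{n+1}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{two}]
The first assertion follows from Theorem~\ref{main} and Lemma~\ref{shape}. Let
$(a,b)$ be zeta-like, and put $P=Q(a)$. By \eqref{size} and (ii),
$qa\le w\le qP$. So $a$ has the required form. By (iii), $Q(b)>a$. We always have
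$a\ge P/q$, and $a\ge P/2$ if $a$ is `even'. So $Q(b)\ge P$ if $q$ is prime or
$w$ is `even'.

Assume that $Q(b)\ge P$. As $b<qP$, Lemma~\ref{shape}(2) applies. It gives
$Q(b)\le2b<2qP$, so $Q(b)$ divides $qP$, and hence $M_2\le qP$. Repeating each
term in the expression for $b$ exactly $Q(b)/P$ times, we get the required form,
with $\nu P=M_2\ge w$.
\end{proof}

Let us make the eulerian pairs explicit. Here $a=P(1-q^{-k})$, and the condition
$a+b\le\nu P=M_2$ reads
\[
1-q^{-k}\le\sum_{i=1}^\nu q^{-j_i}.
\]
If $\nu<q$, or if two of the $j_i$ exceed $1$, the right side is at most $1-1/q$.
So equality holds, and the pair is equivalent to $(q-1,(q-1)^2)$ or, for $q=2$,
to $(1,3)$. Otherwise $\nu=q$, and all the $j_i$ but one, say $j$, equal $1$.
Then
\[
M_2-a-b=P(q^{-k}+q^{-j}-q^{-1}).
\]
This is zero only for $q=k=j=2$, which gives $(3,5)$. It is positive exactly when
$\min(j,k)=1$, and it then equals $Pq^{-\max(j,k)}$. The cases $j=1$ and $k=1$
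give the two infinite families of pairs in Corollary~\ref{conj}(3).

\begin{proof}[Proof of Corollary~\ref{three}]
By Lemma~\ref{shape}, the listed tuples satisfy (i)--(iii). Conversely, let
$(s_1,\dotsc,s_r)$ be zeta-like. Put $M=M_r$, $P_i=Mq^{i-r}$ and
$\rho_i=M-w_i$. Then $\rho_1\ge0$, and $\rho_i>0$ for $i>1$.

The pair $(s_{r-1},s_r)$ is eulerian with $\rho_{r-1}>0$. By the preceding
paragraph, $M$ is a power of $p$ and $\rho_{r-1}=P_{r-1}q^{-\max(j,k)}$, where
$\min(j,k)=1$. In particular $w>M/2$. So (ii) gives $Q(s_i)\ge P_i$, and hence
$s_i\ge P_i/q$, for $i<r$.

We now descend on $i\le r-2$, knowing that $\rho_{i+1}=P_iq^{-l}$ for some
$l\ge0$. Since $P_i/q\le s_i\le\rho_{i+1}$, there are three possibilities.
\begin{itemize}
\item $l=1$. Then $s_i=P_i/q$ and $\rho_i=0$, so $i=1$.
\item $l=0$ and $i>1$. Then $s_i<P_i\le Q(s_i)$, and $s_i$ is `even'. By
Lemma~\ref{shape}, $s_i=Q(s_i)(1-q^{-k'})\ge Q(s_i)/2$. So $Q(s_i)=P_i$ and
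$\rho_i=P_{i-1}q^{-(k'-1)}$, and we continue.
\item $l=0$ and $i=1$. Then $s_1\le P_1\le Q(s_1)\le qP_1$.
\end{itemize}
If the descent ends in the first case, then for $r=3$ we get (b) or (c),
according as $k=2$ or $j=2$. For $r>3$, we must have $s_i=P_i(1-1/q)$ for $i\ge3$
and $s_2=P_2(1-q^{-2})$, which is (b).

If it ends in the third case, then $s_i=P_i(1-1/q)$ for all $i\ge2$. Scale the
tuple so that $Q(s_1)=q^n=p^eP_1$, where $1\le p^e\le q$. The sum
$(q^n-P_1)+(P_1-s_1)$ has no carries in base $p$ and has digit sum at most $q-1$.
Since $\sigma(q^n-P_1)=q-q/p^e$, we get $\sigma(P_1-s_1)<q/p^e$. Thus
$\sigma(q^n-p^es_1)\le p^e\sigma(P_1-s_1)<q$, and $p^e$ times the tuple is of
type (a).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{conj}]
(1) Removing the last entry of a tuple in Corollary~\ref{three} leaves a tuple
satisfying (i)--(iii). Together with (B), this shows that each $(s_i,s_{i+1})$ is
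zeta-like. For a zeta-like pair $(a,b)$, we have $qa\le a+b\le qQ(a)\le q^2a$.

(2) By \eqref{last} and Lemma~\ref{decay}, $Q(w)\ge q^{r-1}Q(s_1)/(q-1)$. For
prime $q$, this gives $Q(w)\ge q^{r-1}Q(s_1)\ge w$. So, as in the proof of
Lemma~\ref{shape}, the part of $w$ prime to $q$ is
$q^n-\sum_{i<n}\kappa_iq^i$, with $\kappa_0\ge1$ and $\sum\kappa_i\le q-1$. Its
digits are $q-\kappa_0$ and $q-1-\kappa_i$ for $0<i<n$. None of them is zero. If
two of them were $1$, we would have $\sum\kappa_i\ge2q-3>q-1$.

(3) The pairs were found above. For $q>2$, types (b) and (c) do not have `even'
weight, and type (a) has `even' weight exactly when $\sigma(k)=1$.
\end{proof}

\section{Examples}

\subsection{The case \texorpdfstring{$q=3$}{q=3}}
Corollary~\ref{two} gives the following table for depth two and weight at most
$81$. Each $b$ is followed by $M_2-b$ in parentheses. The zeta-like pairs are
obtained by taking $a$ and $b$ from the same block, with $a\le M_2-b$.

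\begin{center}
\begin{tabular}{c l l}\toprule
$Q(a)$ & $a$ & $b$\\ \midrule
3 & 1, 2 & 2 (1), 4 (2), 6 (3), 8 (1)\\ \midrule
9 & 3, 5, 6, 7, 8 & 6 (3), 12 (6), 14 (4), 18 (9), 20 (7), 22 (5), 24 (3)\\ \midrule
27 & 9, 15, 17, 18, 21, & 18 (9), 36 (18), 42 (12), 44 (10), 54 (27), 60 (21),\\
 & 23, 24, 25, 26 & 62 (19), 66 (15), 68 (13), 70 (11), 72 (9)\\
\bottomrule
\end{tabular}
\end{center}

\noindent
Those not divisible by $3$ are exactly the thirty pairs found numerically in
\cite[\S6]{LRT}.

\subsection{The family \texorpdfstring{\eqref{new}}{(3.1)}}
Let $a=pq^n$ and $b=(q^2+\nu(q-1))q^n-1$, with $p\le\nu<q$ and $n\ge1$. Then
$Q(a)=pq^{n+1}$. Also $\sigma(b-1)=(n+1)(q-1)-1$, so $b$ is `even' and
$Q(b)\ge q^{n+1}$. Therefore
\[
w<(q+\nu)q^{n+1}\le\min(M_2,\ qQ(a)),
\]
and the ratio is $S_1(a)=\ell_1^{-a}$.

In the families of \cite{LRT, KL, Chen}, the weight is, up to a power of $p$, a
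power of $q$ minus fewer than $q$ smaller powers of $q$. So $Q(w)\ge w$ for all
of them. For $q=4$ and $\nu=3$, on the other hand, we have $w=27\cdot4^n-1$ and
$Q(w)=16\cdot4^n<w$. The first case is
\[
\zeta(8,99)=\zeta(107)/[1]^8\qquad(q=4).
\]
In degree $d=2$, Theorem~\ref{ratio} asserts here that
$1+S_1(99)=[2]^8S_1(107)$. As a check, with $x=1/[1]$, formula (A) gives
$S_1(s)=\sum_{0\le 4i<s}\binom{s-1-3i}{i}x^{s-3i}$, and both sides come out as
\[
1+x^{27}+x^{51}+x^{63}+x^{75}+x^{87}+x^{96}+x^{99}.
\]

\begin{thebibliography}{IKLNP}

\bibitem[An]{An} G. W. Anderson, \emph{An elementary approach to $L$-functions
mod $p$}, J. Number Theory 80 (2000), 291--303.

\bibitem[AT1]{AT1} G. W. Anderson and D. S. Thakur, \emph{Tensor powers of the
Carlitz module and zeta values}, Ann. of Math. 132 (1990), 159--191.

\bibitem[AT2]{AT2} G. W. Anderson and D. S. Thakur, \emph{Multizeta values for
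$\F_q[t]$, their period interpretation, and relations between them}, Int. Math.
Res. Not. (2009), 2038--2055.

\bibitem[B]{B} G. B\"ockle, \emph{The distribution of the zeros of the Goss
zeta-function for $A=\F_2[x,y]/(y^2+y+x^3+x+1)$}, Math. Z. 275 (2013), 835--861.

\bibitem[C]{C} L. Carlitz, \emph{On certain functions connected with polynomials
in a Galois field}, Duke Math. J. 1 (1935), 137--168.

\bibitem[Ch]{Ch} C.-Y. Chang, \emph{Linear independence of monomials of multizeta
values in positive characteristic}, Compos. Math. 150 (2014), 1789--1808.

\bibitem[CCM]{CCM} C.-Y. Chang, Y.-T. Chen and Y. Mishiba, \emph{On Thakur's
basis conjecture for multiple zeta values in positive characteristic}, Forum
Math. Pi 11 (2023), e26.

\bibitem[CGM]{CGM} C.-Y. Chang, N. Green and Y. Mishiba, \emph{Taylor
coefficients of Anderson--Thakur series and explicit formulae}, Math. Ann. 379
(2021); arXiv:1902.06879.

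\bibitem[CPY]{CPY} C.-Y. Chang, M. A. Papanikolas and J. Yu, \emph{An effective
criterion for Eulerian multizeta values in positive characteristic}, J. Eur.
Math. Soc. 21 (2019), 405--440; arXiv:1411.0124.

\bibitem[Che]{Chen} H.-J. Chen, \emph{Anderson--Thakur polynomials and multizeta
values in positive characteristic}, Asian J. Math. 21 (2017); arXiv:1506.06463.

\bibitem[De]{De} F. Demeslay, \emph{Formules de classes en caract\'eristique
positive}, Th\`ese, Universit\'e de Caen, 2015.

\bibitem[Dw]{Dw} B. Dwork, \emph{On the rationality of the zeta function of an
algebraic variety}, Amer. J. Math. 82 (1960), 631--648.

\bibitem[IKLNP]{IKLNP} B.-H. Im, H. Kim, K. N. Le, T. Ngo Dac and L. H. Pham,
\emph{Zagier--Hoffman's conjectures in positive characteristic}, Forum Math. Pi
12 (2024), e18.

\bibitem[KL]{KL} Y.-L. Kuan and Y.-H. Lin, \emph{Criterion for deciding zeta-like
multizeta values in positive characteristic}, Exp. Math. 25 (2016), 246--256.

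\bibitem[LR]{LR} J. A. Lara Rodr\'iguez, \emph{Two term relations between
multizeta of depth two for $\F_q[t]$}, arXiv:2208.06277.

\bibitem[LRT]{LRT} J. A. Lara Rodr\'iguez and D. S. Thakur, \emph{Zeta-like
multizeta values for $\F_q[t]$}, Indian J. Pure Appl. Math. 45 (2014);
arXiv:1312.4928.

\bibitem[LN]{LN} H. H. Le and T. Ngo Dac, \emph{Zeta-like multiple zeta values in
positive characteristic}, Math. Z. 301 (2022).

\bibitem[ND]{ND} T. Ngo Dac, \emph{On Zagier--Hoffman's conjectures in positive
characteristic}, Ann. of Math. 194 (2021), 361--392.

\bibitem[PP]{PP} F. Pellarin and R. Perkins, \emph{On twisted $A$-harmonic sums
and Carlitz finite zeta values}, arXiv:1512.05953.

\bibitem[Sh]{Sh} J. T. Sheats, \emph{The Riemann hypothesis for the Goss zeta
function for $\F_q[T]$}, J. Number Theory 71 (1998), 121--157.

\bibitem[T1]{T} D. S. Thakur, \emph{Function Field Arithmetic}, World Scientific,
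2004.

\bibitem[T2]{Tm} D. S. Thakur, \emph{Relations between multizeta values for
$\F_q[t]$}, Int. Math. Res. Not. (2009), 2318--2346.

\bibitem[T3]{Tp} D. S. Thakur, \emph{Power sums with applications to multizeta
and zeta zero distribution for $\F_q[t]$}, Finite Fields Appl. 15 (2009),
534--552.

\end{thebibliography}

\end{document}
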